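\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\ee}{\mathbf{e}}
\numberwithin{equation}{section}

\begin{document}

\title[A square root law for the gap]{Lipschitz regularity for functionals with nonstandard growth: a square root law for the gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a factor of order $\sqrt{\log n}$, the largest gap for which bounded scalar minimizers of autonomous functionals with $(p,q)$-growth are locally Lipschitz in high dimension $n$. Regularity holds if $q/p\le 1+1/(2\sqrt n)$, and it can fail if $q\ge p+2+Cp\sqrt{\log n/n}$, with an absolute constant $C$. For $p\ge\sqrt n$ no boundedness assumption is needed, and the optimal bound on $q/p$ is $1+n^{-1/2+o(1)}$ rather than $1+O(1/n)$.
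\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

This paper is concerned with the interior Lipschitz regularity of scalar local minimizers of
\begin{align}\label{func}
w\mapsto\int_\Omega F(Dw)\,dx,\qquad \Omega\subset\R^n,\quad n\ge2,
\end{align}
when the eigenvalues of $D^2F(z)$ lie between constant multiples of $|z|^{p-2}$ and $|z|^{q-2}$ for large $|z|$. The question is how far apart $p$ and $q$ may be. We show that for large $p$ the correct scale of $q/p-1$ is $n^{-1/2}$, up to a logarithm.

The problem goes back to Marcellini \cite{Mar89,Mar91}, who proved Lipschitz regularity for $q/p<1+2/n$. Bella and Sch\"affner \cite{BS20,BS24} improved this to
\begin{align}\label{BS}
\frac qp<1+\frac2{n-1},
\end{align}
and Sch\"affner \cite{Sch24} reached $q<3p$ in the plane. Under an additional structure condition, called Legendre growth, De Filippis, Koch and Kristensen \cite{DKK24} obtained $q/p<1+2/(n-3)$ for $p\ge2$ and $n\ge4$. For bounded minimizers it is also enough that $q<p+2$; see \cite{BF02,AT21} and the related results in \cite{Choe92,CKP11}. We refer to \cite{MR21} for a survey.

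In the opposite direction there are the unbounded minimizers of Giaquinta \cite{Gia87}, Marcellini \cite{Mar91} and Hong \cite{Hong92}. Hirsch and Sch\"affner \cite{HS21} showed that the sharp condition for boundedness is
\begin{align}\label{HS}
\frac1p-\frac1q\le\frac1{n-1}.
\end{align}
The corresponding question for the gradient was left open; see the discussions in \cite{BS20,BS24,DKK24}. The examples just mentioned say nothing about bounded minimizers, and nothing at all when $p\ge n-1$. A bounded non-Lipschitz minimizer was recently found by De Filippis \cite{DF26}, for an integrand of linear growth.

For special structures no gap condition is needed. Bousquet and Brasco \cite{BB20} proved this for bounded minimizers of orthotropic functionals. Byun and Kim \cite{BK25}, whose paper is our starting point, proved it for viscosity solutions of anisotropic fully nonlinear equations, and raised the question of which condition on the exponents is needed once the solution is bounded. We address this question without any directional structure.

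Our assumptions are the following, with $1<p\le q<\infty$ and $0<\lambda\le\Lambda$.
\begin{description}
\item[(A1)] $F:\R^n\to\R$ is convex, and of class $C^2$ in $\{|z|>1\}$.
\item[(A2)] $\lambda|z|^{p-2}I\le D^2F(z)\le\Lambda|z|^{q-2}I$ for $|z|>1$.
\end{description}
They cover, for example,
\begin{enumerate}
\item the anisotropic integrands $|z|^p+\sum_i|z_i|^{p_i}$ with $2\le p_i\le q$;
\item the integrands $|z|^p+\sum_kc_k(z\cdot\nu_k-L_k)_+^q$ with $q>2$, $|\nu_k|=1$, $c_k,L_k\ge0$ and $\sum_k c_k<\infty$, which need not be doubling.
\end{enumerate}
A local minimizer is a function $u\in W^{1,1}_{\rm loc}(\Omega)$ with $F(Du)\in L^1_{\rm loc}(\Omega)$ whose energy cannot be lowered by a compactly supported $W^{1,1}$ perturbation. Here are the main theorems.

\begin{thm}\label{Main}
Assume {\rm(A1)}, {\rm(A2)} and
\begin{align}\label{gap}
\frac qp\le1+\frac1{2\sqrt n}.
\end{align}
Then every bounded local minimizer $u$ of \eqref{func} in $B_1$ satisfies
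\begin{align*}
\norm{Du}_{L^\infty(B_{1/2})}\le C\big(n,p,q,\lambda,\Lambda,\norm{F}_{L^\infty(B_2)},\norm{u}_{L^\infty(B_1)}\big).
\end{align*}
If also \eqref{HS} holds, which is automatic for $p\ge\sqrt n/2$, then every local minimizer is locally Lipschitz.
\end{thm}

\begin{thm}\label{Counter}
There are absolute constants $n_0$ and $C_0$ with the following property. Let $n\ge n_0$, $p>1$ and
\begin{align*}
q\ge p+2+C_0\,p\sqrt{\frac{\log n}{n}}.
\end{align*}
Then there are $F\in C^\infty(\R^n)$ and $0<\lambda\le\Lambda$ with
\begin{align}\label{smoothpq}
\lambda(1+|z|^2)^{\frac{p-2}2}I\le D^2F(z)\le\Lambda(1+|z|^2)^{\frac{q-2}2}I\qquad\text{for all }z\in\R^n,
\end{align}
and a bounded local minimizer of \eqref{func} in $B_1$ which is not Lipschitz in any neighborhood of the origin.
\end{thm}

Let $q^*(n,p)$ be the supremum of those $q$ for which (A1) and (A2) force all local minimizers to be locally Lipschitz. Define $q^*_b(n,p)$ in the same way for bounded local minimizers.

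\begin{cor}\label{Cor}
For $n\ge n_0$ we have
\begin{align*}
\max\Big\{2,\frac p{2\sqrt n}\Big\}&\le q_b^*(n,p)-p\le2+C_0\,p\sqrt{\frac{\log n}n}&&\text{for all }p>1,\\
\frac1{2\sqrt n}&\le\frac{q^*(n,p)}p-1\le(C_0+2)\sqrt{\frac{\log n}n}&&\text{for all }p\ge\sqrt n.
\end{align*}
\end{cor}

Some remarks are in order.
\begin{itemize}
\item Condition \eqref{gap} is weaker than \eqref{BS} for $n\ge18$. The lower bound $2$ in the corollary is the known one; it is also contained in Section \ref{sec4}.
\item The dimension $n_0$ does not depend on $p$. For $p>n$ the minimizer in Theorem \ref{Counter} is H\"older continuous and \eqref{HS} holds. Hence the threshold for Lipschitz regularity differs from the threshold for boundedness.
\item We do not determine whether the factor $\sqrt{\log n}$ is necessary, and we have not optimized the constants.
\end{itemize}

Let us describe the main ideas. As in \cite{BK25}, we first prove a H\"older estimate by measuring increments with a gauge adapted to the equation, and then pass to the Lipschitz bound. Our gauge is the convex conjugate $F^*$, that is, we regularize $u$ from above and below by the Hopf--Lax formula. The two regularizations are a subsolution and a supersolution, and they move away from $u$ with speed equal to their energy density. Testing one against the other gives a self-improving estimate for their distance, which uses only the convexity and growth of $F$. With $\epsilon=q/p-1$, the decay exponent can be raised to order $1/(n\epsilon)$, while the Lipschitz estimate needs an exponent of order $\epsilon$. This is the origin of the condition $n\epsilon^2\lesssim1$.

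The counterexample is built in infinitely many stages. At each stage $F$ has an almost flat piece, in which boundary data can be transmitted along one very stiff direction. The data create a thin layer whose level sets form a saddle of very high curvature. At the center of the saddle the gradient is forced into a new flat piece, where the stress $DF$ is larger. Each stage uses seven coordinates, and these can be used again after about $\epsilon^{-2}\log(1/\epsilon)$ stages. We never compute the minimizer; we trap it between barriers. The use of the hodograph transform to match an integrand with a solution is classical; see \cite{MS16} for its role in singular examples. Building barriers by relabeling level sets is an idea we take from \cite{BDG69,MY24}.

Section \ref{sec2} contains notation and preliminary lemmas. Sections \ref{sec3} and \ref{sec4} give the H\"older and Lipschitz estimates, and with them Theorem \ref{Main}. Theorem \ref{Counter} is proved in Section \ref{sec5}, using a lemma on saddles whose proof is postponed to Section \ref{sec6}.

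\section{Notations and Preliminaries}\label{sec2}

We write $\jb z=(1+|z|^2)^{1/2}$, $p'=p/(p-1)$ and $|x|_\infty=\max_i|x_i|$. For symmetric matrices, $A:B=\operatorname{tr}(AB)$ and $A[\xi]=A\xi\cdot\xi$. Assumptions (A1) and (A2) imply
\begin{align}\label{growth}
C^{-1}|z|^p-C\le F(z)\le C(1+|z|^q).
\end{align}

The a priori estimates are proved in the following \emph{regular setting}. The integrand $F$ is smooth, $D^2F>0$, $F(0)=0$, $DF(0)=0$, \eqref{growth} holds, and (A2) holds for $|z|\ge2$. The function $u\in C^\infty(B_1)$ solves $\dv DF(Du)=0$, and $|u|\le M$. Constants then depend only on $n,p,q,\lambda,\Lambda,M$, the constant in \eqref{growth} and the balls involved. The conjugate $F^*(\sigma)=\sup_z(\sigma\cdot z-F(z))$ is smooth and nonnegative. From \eqref{growth} and $DF(z)\cdot z\ge F(z)$ we get
\begin{align}\label{dual}
C^{-1}|\sigma|^{q'}-C\le F^*(\sigma)\le C(1+|\sigma|^{p'}),\qquad |z|\le C(1+|DF(z)|)^{\frac1{p-1}}.
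\end{align}
For $s>0$ define the Hopf--Lax regularizations
\begin{align*}
u^s(x)=\sup_h\{u(x+h)-sF^*(h/s)\},\qquad u_s(x)=\inf_h\{u(x-h)+sF^*(h/s)\}.
\end{align*}
Any $h$ which does at least as well as $h=0$ satisfies $sF^*(h/s)\le2M$, and so $|h|\le Cs^{1/q}$. On a ball $B'\Subset B_1$ we always take $s$ so small that the extrema are attained in the interior. Set $\sigma^s=DF(Du^s)$ and $\sigma_s=DF(Du_s)$.

\begin{lem}\label{HL}
The functions $u_s\le u\le u^s$ are locally Lipschitz in $(x,s)$ and tend to $u$ as $s\to0$. For a.e.\ $x$, the optimal $h$ equals $s\sigma^s(x)$, respectively $s\sigma_s(x)$. Moreover,
\begin{align*}
\partial_su^s=F(Du^s),\quad\partial_su_s=-F(Du_s)\quad\text{a.e.},\qquad \dv\sigma_s\le0\le\dv\sigma^s\quad\text{weakly}.
\end{align*}
\end{lem}

\begin{proof}
An optimal $h$ for $u^s$ satisfies $Du(x+h)=DF^*(h/s)$. At a point of differentiability, $u^s$ has the same derivatives as the function obtained by freezing $h$. This gives the formulas. The functions $u(\cdot+h)-sF^*(h/s)$ are solutions, so their finite maxima are weak subsolutions. A sequence of such maxima converges uniformly to $u^s$. It is uniformly Lipschitz and semiconvex, so the gradients converge a.e., and $\dv\sigma^s\ge0$. The proof for $u_s$ is the same.
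\end{proof}

The next lemma is the theorem of \cite{HS21}. It is stated there for doubling integrands, so we recall the argument in a form which does not use doubling.

\begin{lem}\label{bdd}
If $F$ is convex and \eqref{growth} and \eqref{HS} hold, then local minimizers are locally bounded.
\end{lem}

\begin{proof}
We may assume $F\ge0$, $q>p$ and $B_1\Subset\Omega$. Let $w=(u-k)_+$ and let $0\le\eta\le1$ be a Lipschitz cutoff. On $\{w>0,\ \eta>0\}$ the gradient of $u-\eta^qw$ is $(1-\eta^q)Du+\eta^q(-qwD\eta/\eta)$. Minimality and convexity give
\begin{align*}
\int\eta^q|Dw|^p\le C\,|\{w>0,\ \eta>0\}|+C\int w^q|D\eta|^q.
\end{align*}
Let $1/2\le r<R\le1$. At least half of the radii $t\in(r,R)$ satisfy $\norm w^p_{W^{1,p}(\partial B_t)}\le C(R-r)^{-1}\norm w^p_{W^{1,p}(B_R)}$. Take $\eta$ radial, decreasing from $1$ to $0$ only on those radii, with $|D\eta|\le2/(R-r)$. By \eqref{HS}, $W^{1,p}$ embeds in $L^q$ on spheres. Thus the last integral is at most $C(R-r)^{-2q}\norm w^q_{W^{1,p}(B_R)}$.

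Put $k_j=k+1-2^{-j}$, $r_j=(1+2^{-j})/2$ and $Y_j=\norm{(u-k_j)_+}^p_{W^{1,p}(B_{r_j})}$. With the Sobolev and Chebyshev inequalities we obtain $Y_{j+1}\le C^{j+1}(Y_j^{q/p}+Y_j^{\tilde p/p})$ for some $\tilde p>p$. For $k$ large $Y_0$ is small, so $Y_j\to0$ and $u\le k+1$ in $B_{1/2}$. The lower bound is analogous.
\end{proof}

For the counterexample we fix a smooth convex function $\mm:\R\to\R$ with
\begin{align*}
\mm(\theta)=1\quad\text{for }\theta\le\tfrac12,\qquad\mm(\theta)=\theta\quad\text{for }\theta\ge\tfrac32,
\end{align*}
and put $k_*=\max\mm''$. Then $\mm(\theta)\ge\max\{1,\theta\}$, and both $\mm'$ and $\mm-\theta\mm'$ take values in $[0,1]$. The Landau--Kolmogorov inequality on $(-\infty,\theta]$, applied to the nondecreasing function $\mm'$, gives
\begin{align}\label{LK}
\mm''\le C_j(\mm')^{1-1/j}\qquad\text{for every integer }j\ge2.
\end{align}
For smooth functions $X$ and $Y>0$, with $\theta=X/Y$, we have
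\begin{align}\label{persp}
D^2\big(Y\mm(\theta)\big)=\mm'D^2X+(\mm-\theta\mm')D^2Y+\frac{\mm''}Y(DX-\theta DY)\otimes(DX-\theta DY).
\end{align}
In particular $Y\mm(X/Y)$ is convex if $X$ and $Y$ are.

Finally we state the lemma which provides the level sets of our barriers.

\begin{lem}[The saddle lemma]\label{saddle}
Let $0<\beta<1/2$. There is $C=C(\beta)$ such that the following holds whenever $K\ge C$ and $K^2\le T\le K^{1/\beta}$. There are smooth convex functions $\Phi_1,\Phi_2\ge0$ on $\R^6$ with $\Phi_i(0)=0$ and $|D^2\Phi_i|\le C$, and smooth functions $w^-\le w^+$ on $[-T,T]^6$, with the properties below. We write $\Phi=\Phi_1+\Phi_2$.
\begin{enumerate}
\item[(i)] $|w^\pm(x)|\le C|x|^2+K^{-1/7}$, $|Dw^\pm|\le K^{3/2}$ and $|D^2w^\pm|\le C$.
\item[(ii)] $\mp D^2\Phi(Dw^\pm):D^2w^\pm\ge0$.
\item[(iii)] Let $\xi=Dw^\pm(x)$ and suppose $\min_i\Phi_i(\xi)\le5$. Let $a_i\in[0,1]$ and $c_i\in[0,k_*]$, with $(a_i,c_i)=(1,0)$ if $\Phi_i(\xi)>5$. Then
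\begin{align*}
\mp\sum_{i=1}^2\big(a_iD^2\Phi_i(\xi)+c_iD\Phi_i(\xi)\otimes D\Phi_i(\xi)\big):D^2w^\pm(x)\ge\sum_{i=1}^2\Big(\frac{a_i}K-\frac{Cc_i}{K^2}\Big).
\end{align*}
\item[(iv)] Let $|x|_\infty\ge T/2$, and let $\xi$ differ from $Dw^\pm(x)$ only in coordinates in which $x$ has modulus at least $T/2$. Then $\mp D^2\Phi(\xi):D^2w^\pm(x)\ge-CK^2/T$. If also $|\xi-Dw^\pm(x)|\le1$, then $\min_i\Phi_i(\xi)>5$.
\end{enumerate}
\end{lem}

The proof is given in Section \ref{sec6}.

\section{H\"older estimates for bounded minimizers}\label{sec3}

In this section we work in the regular setting and prove the following estimate.

\begin{prop}\label{Holder}
Assume \eqref{gap}. There is $\alpha\in[0,1)$ with $q-p<2/(1-\alpha)$ such that $|u(x)-u(y)|\le C|x-y|^\alpha$ on every ball $B'\Subset B_1$.
\end{prop}

\begin{proof}
If $q-p<2$ we take $\alpha=0$. So let $q-p\ge2$ and put $\epsilon=q/p-1$. Then $\epsilon\le8^{-1/2}$, $p\ge2/\epsilon>5$ and $q>7$. We study the function
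\begin{align*}
W_s=u^s-u_s+s,
\end{align*}
which is bounded and nondecreasing in $s$.

\smallskip
\textbf{Estimate of the stress.} We claim that, with $\hat s=C_1s^{p/q}$ and $C_1$ large,
\begin{align}\label{stress}
|\sigma^t|+|\sigma_t|\le C\,(W_{\hat s}/t)^{1/q'}\quad\text{a.e.,}\qquad0<t\le s.
\end{align}
By monotonicity of $W$ it suffices to treat $t=s$. Let $h=s\sigma^s(x)$ and $\mathcal E=1+F^*(\sigma^s(x))$. Then $\mathcal E\le C/s$, $|\sigma^s(x)|\le C\mathcal E^{1/q'}$ and $u(x+h)-u(x)\ge s(\mathcal E-1)$. Use this $h$ in the definition of $u^{\hat s}(x)$. By \eqref{dual},
\begin{align*}
u^{\hat s}(x)-u(x)\ge s\mathcal E-s-C\hat s-Cs\mathcal E\,(s/\hat s)^{p'-1}\mathcal E^{p'/q'-1}.
\end{align*}
Since $p'/q'-1=(1-p/q)(p'-1)$, the last term is at most $CC_1^{1-p'}s\mathcal E\le s\mathcal E/2$ in modulus. Hence $s\mathcal E\le CW_{\hat s}(x)$. The same argument applies to $\sigma_s$, and \eqref{stress} follows. In particular, by \eqref{dual},
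\begin{align}\label{lipW}
|Du^s|+|Du_s|\le Cs^{-\kappa},\qquad\kappa=\frac1{q'(p-1)}.
\end{align}

\smallskip
\textbf{A self-improving inequality.} Let $B'\Subset B''\Subset B_1$ and $0<r\le s$. We claim that
\begin{align}\label{core}
\norm{W_r}_{L^n(B')}\le Crs^{-p'/q'}\norm{W_{\hat s}}_{L^n(B'')}
+C\Big(r^{1/q}\norm{W_{\hat s}}^{1/q'}_{L^\infty(B'')}\Big)^{1/n}\norm{W_s}_{L^n(B'')}.
\end{align}
For $0<t\le r$ set
\begin{align*}
w_t=u^s-u_t,\qquad \mathcal B_t=(\sigma^s-\sigma_t)\cdot(Du^s-Du_t)\ge0.
\end{align*}
Note that $0\le u-u_t\le w_t\le W_s$. Let $\eta$ be a cutoff between $B'$ and $B''$. We test $\dv(\sigma^s-\sigma_t)\ge0$ with $\eta w_t^n$ and use \eqref{stress}. This yields
\begin{align}\label{tested}
\int_{B'}w_t^{n-1}\mathcal B_t\le Ct^{-1/q'}\norm{W_{\hat s}}_{L^\infty(B'')}^{1/q'}\int_{B''}W_s^n.
\end{align}
By convexity, $\sigma_t\cdot(Du_t-Du^s)\ge F(Du_t)-F(Du^s)$ and $\sigma^s\cdot Du^s\ge F(Du^s)$. Therefore $\mathcal B_t\ge F(Du_t)-\sigma^s\cdot Du_t$. Young's inequality, \eqref{growth}, \eqref{stress} and $s\le W_{\hat s}\le C$ now give
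\begin{align*}
F(Du_t)\le2\mathcal B_t+C(1+|\sigma^s|^{p'})\le2\mathcal B_t+Cs^{-p'/q'}W_{\hat s}.
\end{align*}
By Lemma \ref{HL}, for a.e.\ $x$,
\begin{align*}
(u-u_r)^n=n\int_0^r(u-u_t)^{n-1}F(Du_t)\,dt\le2n\int_0^rw_t^{n-1}\mathcal B_t\,dt+C(u-u_r)^{n-1}rs^{-p'/q'}W_{\hat s}.
\end{align*}
We absorb the factor $(u-u_r)^{n-1}$ by Young's inequality, integrate over $B'$ and use \eqref{tested}. This bounds $\norm{u-u_r}_{L^n(B')}$ by the right-hand side of \eqref{core}. For $u^r-u$ we argue in the same way with $u^t-u_s$. Finally $r\le rs^{-p'/q'}W_{\hat s}$, and \eqref{core} is proved.

\smallskip
\textbf{Iteration.} Call $\beta\ge0$ \emph{admissible} if $\norm{W_s}_{L^n(B')}\le Cs^\beta$ for every $B'\Subset B_1$ and all small $s$. Clearly $0$ is admissible. By \eqref{lipW}, we have $W_s\ge W_s(x)/2$ on a ball of radius $cs^\kappa W_s(x)$ about $x$. So for admissible $\beta$,
\begin{align}\label{supW}
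\norm{W_s}_{L^\infty(B')}\le Cs^{(\beta-\kappa)/2}.
\end{align}
Apply \eqref{core} with
\begin{align*}
r=s^{1+\vartheta},\qquad\vartheta=\frac p{2nqq'}.
\end{align*}
We obtain $\norm{W_r}_{L^n(B')}\le Cr^\beta(s^{g_1}+s^{g_2})$, where
\begin{align*}
g_1=\vartheta(1-\beta)-\frac{q-p}q\Big(\beta+\frac1{p-1}\Big),\qquad g_2=\frac{1+\vartheta}{nq}-\vartheta\kappa.
\end{align*}
Here $g_2>0$, because $\vartheta\kappa\le p'/(2nq)$ and $p'<2$. Let $\beta_*=(q-p-1)/(p-1)$. For $\beta\le\beta_*$,
\begin{align*}
g_1\ge\frac{p^2}{q(p-1)}\Big(\frac{1-\epsilon}{2nq'}-\epsilon^2\Big)>0,
\end{align*}
since $2n\epsilon^2\le\frac12<\frac67(1-8^{-1/2})\le(1-\epsilon)/q'$. Thus every admissible $\beta\le\beta_*$ can be increased by a fixed amount. After finitely many steps, $\beta_*$ is admissible.

\smallskip
\textbf{Conclusion.} Put $b=(\beta_*-\kappa)/(2\kappa)$. Then $2+2b=1+q'(q-p-1)>q-p$, and in particular $b>0$. By \eqref{lipW} and \eqref{supW},
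\begin{align*}
|u(x)-u(y)|\le Cs^{\kappa b}+Cs^{-\kappa}|x-y|.
\end{align*}
Optimizing in $s$ gives the exponent $\alpha=b/(1+b)$, for which $2/(1-\alpha)=2+2b$.
\end{proof}

\section{Lipschitz estimates for bounded minimizers}\label{sec4}

H\"older continuity is known to enlarge the admissible gap by interpolation; compare \cite{DM21}, and \cite{Choe92,BF02} for $\alpha=0$. We include a proof of the version we need.

\begin{prop}\label{Lip}
In the regular setting, suppose that $|u(x)-u(y)|\le C|x-y|^\alpha$ locally in $B_1$, where $0\le\alpha<1$ and $q-p<2/(1-\alpha)$. Then $|Du|\le C$ on every ball $B'\Subset B_1$.
\end{prop}

\begin{proof}
Let $A=D^2F(Du)$, $v=\max\{|Du|,4\}$ and $m\ge p$. Put $a=m-p+1$ and $h(t)=(t^a-2^a)_+$. Test $\dv(A\,DD_ku)=0$ with $\eta^2h(|Du|)D_ku/|Du|$ and sum over $k$. With $t=|Du|$ we get
\begin{align*}
\int\eta^2\Big\{\frac ht\Big(\sum_kA[DD_ku]-A[Dt]\Big)+h'A[Dt]\Big\}=-2\int\eta h\,ADt\cdot D\eta.
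\end{align*}
Both terms on the left are nonnegative. For $t>2$ we have $h/t\le h'$ and $h^2/h'\le t^{a+1}$, and for $t\ge4$ we have $h\ge t^a/2$. The Cauchy--Schwarz inequality and (A2) yield
\begin{align}\label{Cacc}
\int_{\{|Du|>4\}}\eta^2v^{m-2}|D^2u|^2\le C\int v^{m+q-p}|D\eta|^2,
\end{align}
with $C$ independent of $m$.

Let $b=\alpha/(1-\alpha)$. For large $L$, a mollification $u_L$ of $u$ satisfies $|Du_L|\le L/2$ and $|u-u_L|\le CL^{-b}$ on the support of $\eta$. Let $\phi=\min\{(|Du|/L-1)_+,1\}$. Integration by parts gives
\begin{align*}
\frac12\int\eta^2\phi^2|Du|^2\le\int\eta^2\phi^2Du\cdot D(u-u_L)\le CL^{-b}\int\eta\phi|Du|\big(\eta L^{-1}|D^2u|+|D\eta|\big).
\end{align*}
Hence
\begin{align*}
L^{2+2b}\int_{\{|Du|>2L\}}\eta^2\le C\int_{\{|Du|>L\}}\big(\eta^2L^{-2}|D^2u|^2+|D\eta|^2\big).
\end{align*}
For $m>\max\{2,p\}$ we multiply by $L^m$, sum over dyadic $L$ and use \eqref{Cacc}:
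\begin{align*}
\int\eta^2v^{m+2+2b}\le C_m+C_m\int v^{m+q-p}|D\eta|^2.
\end{align*}
Take for $\eta$ a high power of a cutoff function. Since $q-p<2+2b$, Young's inequality absorbs the last integral. So $v$ is bounded in $L^m_{\rm loc}$ for every $m$.

Finally, let $\chi=n/(n-1)$. By \eqref{Cacc} and the Sobolev inequality,
\begin{align*}
\Big(\int_{B_r}v^{\chi m}\Big)^{1/\chi}\le\frac{Cm^2}{(R-r)^2}\int_{B_R}v^{m+q-p}\qquad\text{for }r<R<1.
\end{align*}
Moser's iteration along $m_{j+1}=\chi(m_j-q+p)$, started at $m_0=nq$, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $B=B_{3/4}$, and let $u_j$ be mollifications converging to $u$. By Jensen's inequality, $\limsup_j\int_BF(Du_j)\le\int_BF(Du)$. Let $F_j=F*\varrho_{\varepsilon_j}+\varepsilon_j\jb z^p$, with an even mollifier $\varrho$, so that $F_j\ge F$. We choose $\varepsilon_j<1/2$ so small that $\int_BF_j(Du_j)\le\int_BF(Du_j)+1/j$.

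Smooth data on a ball satisfy the bounded slope condition. Hence $\int_BF_j(Dw)$ has a Lipschitz minimizer $v_j$ with boundary values $u_j$, which is smooth in $B$ and bounded by $\norm u_{L^\infty}$; see \cite{Giusti}. After rescaling and subtracting from $F_j$ its tangent plane at $0$, we are in the regular setting with uniform constants. Propositions \ref{Holder} and \ref{Lip} give $|Dv_j|\le C$ in $B_{1/2}$.

A subsequence converges weakly to some $v\in u+W^{1,p}_0(B)$ with $\int_BF(Dv)\le\int_BF(Du)$. Comparing $u$ with $(u+v)/2$, we see that $F$ is affine on the segment from $Du$ to $Dv$ a.e. By (A2), $Du=Dv$ a.e.\ where $|Du|>1$. This proves the estimate.

The last assertion follows from Lemma \ref{bdd}. If $p\ge\sqrt n/2$, then \eqref{gap} gives $1/p-1/q=(q/p-1)/q\le1/n$.
\end{proof}

The same proof, with $\alpha=0$ in Proposition \ref{Lip}, covers bounded minimizers when $q<p+2$. Corollary \ref{Cor} therefore follows once Theorem \ref{Counter} is proved.

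\section{A bounded minimizer which is not Lipschitz}\label{sec5}

Fix $0<\epsilon<1$ and $p>1$, and let $q=(1+\epsilon)p+2$. We construct the example in a dimension at most $C\epsilon^{-2}\log(2/\epsilon)$, with $C$ absolute.

\subsection*{Parameters}
Let $a=4/(4+\epsilon p)$ and $b=1-a=\epsilon pa/4$. Then
\begin{align*}
b\ge\epsilon/5,\qquad1\le pa+b\le5/\epsilon,\qquad(q-2)a=pa+4b.
\end{align*}
Put
\begin{align*}
\gamma=\epsilon/20,\qquad\delta=c\,\epsilon,\qquad A=1+\epsilon\delta,\qquad\beta=(A-1)b/4,
\end{align*}
where $c$ is a small absolute constant. The symbol $O(\delta)$ always has an absolute implied constant, and $c$ is chosen so that each of the finitely many such terms below is less than $\gamma/2$ in modulus. Let $J$ and $N$ be the least integers with $A^{-J}\le1-\gamma$ and $A^{-N}\le\delta$. Then
\begin{align}\label{JN}
A^{-J-1}\ge1-2\gamma,\qquad 2\le J+1<N\le C\epsilon^{-2}\log(2/\epsilon).
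\end{align}
For a small $\rho_0>0$ and $k\in\mathbb Z$ define
\begin{gather*}
\rho_k=\rho_0^{A^k},\qquad L_k=\rho_k^{-a},\qquad K_k=\rho_k^{-\beta},\qquad r_k=\rho_kK_k^{-1/20},\qquad\omega_{k+1}=L_k\rho_kK_k^{-2-1/15},\\
\tau_k=L_k^{p-1}/\rho_k=\rho_k^{-pa-b},\qquad E_k=\tau_kL_k,\qquad\mu_k=E_kr_{k-J}/\omega_k.
\end{gather*}
One should think of $\rho_k$, $L_k$, $\omega_k$ and $\tau_k$ as the length, slope, oscillation and stress at stage $k$.

From now on, other constants may depend on $p$ and $\epsilon$, but not on $k$ or $\rho_0$. We write $X\ll Y$ if $X/Y\to0$ as $\rho_0\to0$, uniformly in $k\ge-N$. Comparing exponents, we find
\begin{gather}
L_k\rho_k|\log\rho_k|\ll\omega_k,\qquad\omega_{k+1}\ll\omega_k,\qquad\omega_{k+1}/r_k\ll L_kK_k^{-2},\qquad\rho_k\ll r_{k-1},\label{par1}\\
\omega_k=\rho_k^{b+O(\delta)},\quad K_k=\rho_k^{O(\delta)},\quad r_{k-N}=\rho_k^{O(\delta)},\quad\tau_{k+1}=\tau_k\rho_k^{O(\delta)},\quad\mu_k=\tau_k\rho_k^{-\gamma+O(\delta)}.\label{par2}
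\end{gather}

We use points $(x,t)\in\R^{7N}\times\R$ and gradients $(z,\zeta)$. The coordinates of $\R^{7N}$ are split into $N$ blocks of seven, indexed modulo $N$. We write $i\in[k]$ if the $i$-th coordinate is in block $k$, and $z^{[k]}$ for the part of $z$ in that block. The coordinate vectors are $e_i$, and $\ee_k$ is the last coordinate vector of block $k$.

Fix an even smooth $\chi:\R\to[0,1]$ with $\chi=0$ on $[-\frac12,\frac12]$, $\chi=1$ outside $(-1,1)$ and $|\chi'|\le3$. Fix $\varphi\in C_c^\infty(-\frac12,\frac12)$ and $c_*\in(0,\frac14)$ with
\begin{align*}
|\varphi|\le\frac1{100N},\qquad|\varphi'|\le6,\qquad\varphi(s)=6s\quad\text{for }|s|\le c_*.
\end{align*}
For $k\ge0$ define the nested boxes
\begin{align*}
Q_k=\{x:|x_i|<d_{k,i}\text{ for all }i\},\qquad d_{k,i}=c_*^{k-j}r_j\quad\text{if }i\in[j],\ k-N\le j<k.
\end{align*}
The half-width of $Q_k$ in block $k$ is $d_k=c_*^Nr_{k-N}=\rho_k^{O(\delta)}$. Let $h_k=36\omega_k/d_k=\rho_k^{b+O(\delta)}$, and define slopes
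\begin{align*}
\ell_0=\sum_{j=-N}^{-1}L_j\ee_j,\qquad\ell_{k+1}=\ell_k+(L_k-h_k)\ee_k+6\omega_k\sum_{i\notin[k]}\frac{e_i}{d_{k,i}}.
\end{align*}
Every coordinate of $\ell_k$ is nondecreasing in $k$. By \eqref{par1},
\begin{align}\label{small}
\omega_k/d_{k,i}\ll L_jK_j^{-2}\qquad\text{if }i\in[j],\ k-N\le j<k.
\end{align}
It follows that
\begin{align}\label{slopes}
|\ell_k|\le2L_{k-1},\qquad|\ell_k^{[k]}|\le3L_{k-N},\qquad\ell_k\cdot\ee_j\ge L_j-1\quad(-N\le j<k).
\end{align}
At stage $k$ we apply Lemma \ref{saddle} with $K=K_k$ and $T=d_k/\rho_k$. We omit the index $k$ when only one stage is involved.

\subsection*{The integrand}
Write $(z-\ell_k+h_k\ee_k)^{[k]}=(z',s)\in\R^6\times\R$. There are smooth convex functions $P_{k,1},P_{k,2}\ge0$ of $z^{[k]}$ such that
\begin{align}\label{P}
P_{k,i}=s\,\Phi_i(K^2z'/s)\quad\text{near }\{s\ge h/2,\ |z'|\le s\},\qquad|DP_{k,i}|\le CK^5,\quad|D^2P_{k,i}|\le CK^{10}/h.
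\end{align}
Indeed, by scaling we may take $h=1$. The functions $\tilde P=s\Phi_i(K^2z'/s)$, for $s>0$, and $B=K^5(\jb{z'}-3s)$ are convex, and $B\le0$ on the set in \eqref{P}. Take $\tilde P+\mm(B-\tilde P)-1$ where $12s>\jb{z'}$, and $B-1$ where $6s<\jb{z'}$. The definitions agree on the overlap, because there $\tilde P\le CK^4\jb{z'}$ and $B\ge K^5\jb{z'}/2$. The result is locally convex and has the stated bounds. Note that $P_{k,i}(\ell_k)=0$.

With an absolute constant $C_3$ to be fixed in Lemma \ref{barrier}, let
\begin{align*}
Z_k(\zeta)=\tau_k\rho_k^{-C_3\delta}\Big(\sqrt{\omega_{k+1}^2+\zeta^2}-\omega_{k+1}\Big),\qquad H_k(z)=(6\tau_k\ee_k+\mu_k\ee_{k-J})\cdot(z-\ell_{k+1}).
\end{align*}
We look for functions $G_k(z,\zeta)\ge0$, $k\ge0$, satisfying
\begin{align}\label{rec}
G_k=Z_k+H_k+\frac{Y_k}2\sum_{i=1}^2\mm(\theta_{k,i}),\qquad Y_k=E_k+G_{k+1},\qquad\theta_{k,i}=\frac{\tau_kP_{k,i}-H_k}{Y_k}.
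\end{align}
We say that stage $k$ is \emph{closed} at a point if both $\theta_{k,i}>3/2$, and \emph{open} if both $\theta_{k,i}<1/2$. Near such a point,
\begin{align}\label{oc}
G_k=Z_k+\frac{\tau_k}2(P_{k,1}+P_{k,2})\quad\text{(closed)},\qquad G_k=Z_k+H_k+E_k+G_{k+1}\quad\text{(open)}.
\end{align}
At every point $G_k$ is at least as large as both of these expressions. If stage $k+1$ is closed, then by \eqref{par2} and \eqref{P},
\begin{align}\label{closedbd}
G_{k+1}\le\tau_k\rho_k^{O(\delta)}\big(|(z-\ell_{k+1})^{[k+1]}|+|\zeta|\big).
\end{align}

\begin{lem}\label{integrand}
There are smooth convex $G_k\ge0$ satisfying \eqref{rec}, and stage $k$ is closed wherever $|(z,\zeta)|\le L_{k-J}/2$. The integrand $F=\jb{(z,\zeta)}^p+G_0$ satisfies \eqref{smoothpq}.
\end{lem}

\begin{proof}
For $m\ge0$, set $G^m_{m+1}=0$ and define $G^m_m,\dots,G^m_0$ by \eqref{rec}. These functions are smooth, convex and nonnegative.

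We show by downward induction that stage $k\le m$ is closed where $|(z,\zeta)|\le L_{k-J}/2$. There \eqref{slopes} gives $-H_k\ge5E_k+\mu_kL_{k-J}/3$. By the induction hypothesis, \eqref{closedbd}, \eqref{slopes} and \eqref{par2},
\begin{align*}
G^m_{k+1}\le\tau_k\rho_k^{O(\delta)}L_{k-J}\ll\mu_kL_{k-J}.
\end{align*}
Hence $\theta_{k,i}\ge2$. It follows that $G_k^{m'}=G_k^m$ on the ball of radius $L_{m-J}/2$ for all $m'\ge m\ge k$. We let $G_k=\lim_mG^m_k$.

A positive function $Y$ with bounded Hessian satisfies $|DY|^2\le2Y\norm{D^2Y}_\infty$. So \eqref{persp}, \eqref{P} and \eqref{par2} give
\begin{align*}
\norm{D^2G^m_k}_\infty&\le\norm{Z_k''}_\infty+\frac{C\tau_kK_k^{10}}{h_k}+\frac{C(\tau_kK_k^5+\mu_k)^2}{E_k}+C\norm{D^2G^m_{k+1}}_\infty\\
&\le\tau_k\rho_k^{-b-3\gamma}+C\norm{D^2G^m_{k+1}}_\infty.
\end{align*}
As $\rho_m$ decays doubly exponentially, $\norm{D^2G_0^m}_\infty\le C\rho_m^{-pa-2b-4\gamma}$. Where $L_{m-J-1}/2\le|(z,\zeta)|<L_{m-J}/2$ we have $G_0=G_0^m$ and, by \eqref{JN},
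\begin{align*}
|(z,\zeta)|^{q-2}\ge C^{-1}\rho_m^{-(pa+4b)(1-2\gamma)}.
\end{align*}
Now $2\gamma(pa+4b)\le b$ and $4\gamma\le b$. This proves the upper bound in \eqref{smoothpq}. The lower bound comes from the term $\jb{\cdot}^p$.
\end{proof}

\subsection*{The barriers}
Fix $k\ge0$ and write $x^{[k]}=(x',y)\in\R^6\times\R$. Let
\begin{align*}
v^\pm(x')=\rho K^{-2}w^\pm(x'/\rho),\qquad g^\pm(s)=hs+(L-h)\rho\int_0^{s/\rho}\frac{d\theta}{\mm(|\theta|)}\pm3\omega_k\chi(2s/d).
\end{align*}
By Lemma \ref{saddle}(i), $|Dv^\pm|\ll1$ and $|v^\pm|\ll d$. Both functions $g=g^\pm$ satisfy
\begin{align}\label{g}
\frac h2\le g'\le L,\qquad|g''|\le\frac{C(g')^2}{L\rho},\qquad g(s)=Ls\quad\text{for }|s|\le\frac\rho2.
\end{align}
Here we used $g'\ge h/2+(L-h)/\mm(|s|/\rho)$ and $L\rho\le hd$. For $|s|\le1$ the integral term in $g$ is at most $CL\rho|\log\rho|\ll\omega_k$. On $\overline{Q_k}\times[-1,1]$ define
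\begin{align*}
U_k^\pm(x,t)={}&\ell_k\cdot x+g^\pm\big(y+v^\pm(x')\big)-hy+\omega_k\sum_{i\notin[k]}\varphi\Big(\frac{x_i}{d_{k,i}}\Big)\\
&\pm2\omega_k\sum_{i:\,e_i\ne\ee_k}\chi\Big(\frac{x_i}{d_{k,i}}\Big)\pm\frac{\omega_{k+1}}4(3-t^2).
\end{align*}
Then $U_k^-\le U_k^+$, and
\begin{align}
\pm(U_k^\pm-\ell_k\cdot x)&\ge-\tfrac1{10}\omega_k&&\text{for }x\in\overline{Q_k},\label{Ua}\\
\pm(U_k^\pm-\ell_k\cdot x)&\ge\tfrac32\omega_k&&\text{for }x\in\partial Q_k,\label{Ub}\\
\tfrac13\omega_{k+1}\le\pm(U_k^\pm-\ell_{k+1}\cdot x)&\le\omega_{k+1}&&\text{for }x\in\overline{Q_{k+1}}.\label{Uc}
\end{align}
For \eqref{Ua}, use $h|v^\pm|\ll\omega_k$ and the bound on $\varphi$. For \eqref{Ub}, note also that one of the cutoffs equals $1$; if $|y|=d$, this is the one in $g^\pm$. On $\overline{Q_{k+1}}$ we have
\begin{align*}
U_k^\pm=\ell_{k+1}\cdot x+Lv^\pm\pm\tfrac14\omega_{k+1}(3-t^2),\qquad L|v^\pm|\le CL\rho K^{-2-1/10}\ll\omega_{k+1},
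\end{align*}
which gives \eqref{Uc}.

Let $(z,\zeta)$ be a value of $DU_k^\pm$. Then $|\zeta|\le\omega_{k+1}/2$ and $|z_i-(\ell_k)_i|\le6\omega_k/d_{k,i}$ for $i\notin[k]$, while $(z-\ell_k)\cdot\ee_k=g'-h$. Together with \eqref{small} and \eqref{slopes}, this shows that
\begin{align}\label{range}
\tfrac12L_{k-1}\le|(z,\zeta)|\le3L_k,\qquad\ell_{k-1}\cdot\ee_j\le z\cdot\ee_j\le\ell_{k+1}\cdot\ee_j\quad\text{for all }j.
\end{align}
The lower bound for $z\cdot\ee_j$ is asserted for $k\ge1$. It holds because the increment from $\ell_{k-1}$ to $\ell_k$ in the direction $e_i=\ee_j$ is much larger than $\omega_k/d_{k,i}$.

\begin{lem}\label{states}
At every value of $DU_k^\pm$, the stages $j>k$ are closed, the stages $j<k$ are open, and $G_{k+1}\ll E_k$.
\end{lem}

\begin{proof}
The stages $j>k+J$ are closed by Lemma \ref{integrand}, since $3L_k\le L_{k+1}/2$. Let $k\le j\le k+J$, and suppose that stage $j+1$ is closed. By \eqref{JN}, $\rho_{j+1}\ge\rho_k^2$ and block $j+1$ is none of the blocks $k,\dots,j$. Its width in $Q_k,\dots,Q_j$ is $\rho_k^{O(\delta)}$. So $|(z-\ell_{j+1})^{[j+1]}|\le\rho_k^{b+O(\delta)}$, and \eqref{closedbd} gives $G_{j+1}\ll E_j$. If $j>k$, then \eqref{range} gives $H_j\le-6\tau_j(L_j-h_j)\le-5E_j$, so stage $j$ is closed. Downward induction proves the first and last claims.

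Now let $j<k$. By \eqref{range}, $H_j\ge0$ if $j\le k-2$, while
\begin{align*}
|H_{k-1}|\le C\tau_{k-1}\frac{\omega_k}{r_{k-1}}+C\mu_{k-1}\frac{\omega_k}{r_{k-1-J}}\ll E_{k-1}.
\end{align*}
Since always $G_j\ge H_j+E_j+G_{j+1}$, we get $Y_j\ge E_{k-1}/2$ for all $j<k$. It remains to show that $\tau_jP_{j,i}\ll Y_j$.

If $j>k-N$, then $|(z-\ell_{j+1})^{[j]}|\ll L_jK_j^{-2}$ by \eqref{small}. The point $\ell_{j+1}$ corresponds to $(z',s)=(0,L_j)$ in \eqref{P}, so $P_{j,i}\ll L_j$. If $j\le k-N$, then $\tau_j\le\tau_k^\delta\le\tau_k\rho_k^{1/2}$. Hence $\tau_jP_{j,i}\le C\tau_k\rho_k^{1/2}K_k^5L_k\ll E_{k-1}$.
\end{proof}

\begin{lem}\label{barrier}
If $C_3$ is a large absolute constant and $\rho_0$ is small, then $\mp\dv DF(DU_k^\pm)\ge0$ in $Q_k\times(-1,1)$ for all $k\ge0$.
\end{lem}

\begin{proof}
We treat $U=U_k^-$; the proof for $U_k^+$ is obtained by reversing signs. By Lemma \ref{states} and \eqref{oc}, near each value of $DU$,
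\begin{align*}
F=\jb{\cdot}^p+\text{affine}+\sum_{j<k}Z_j+G_k,\qquad Y_k=E_k+Z_{k+1}+\frac{\tau_{k+1}}2(P_{k+1,1}+P_{k+1,2}).
\end{align*}
So there $G_k$ depends only on $\zeta$, $z^{[k+1]}$, $z\cdot\ee_{k-J}$ and $z^{[k]}$, which are disjoint groups of variables. The matrix $D^2U$ is diagonal outside block $k$. Thus
\begin{align*}
D^2F(DU):D^2U=I_1+I_2+I_3+I_4+I_5,
\end{align*}
where $I_1$ comes from $\jb\cdot^p$, and $I_2,\dots,I_5$ are the contributions of $G_0$ in these four groups. We write $\mm_i'=\mm'(\theta_{k,i})$ and $\mm_i''=\mm''(\theta_{k,i})$. The constants in the terms $O(\delta)$ in this proof do not depend on $C_3$.

\smallskip
\textbf{Estimates of $I_1,\dots,I_4$.} By \eqref{g}, \eqref{small} and \eqref{par1}, $|D^2U|\le CL/\rho$. With \eqref{range} this gives
\begin{align*}
|I_1|\le\rho^{O(\delta)}L^{p-1}/\rho=\tau\rho^{O(\delta)}.
\end{align*}
Since $U_{tt}=\omega_{k+1}/2$, $|U_t|\le\omega_{k+1}/2$, and all terms are convex in $\zeta$,
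\begin{align*}
I_2\ge Z_k''(U_t)\,U_{tt}\ge\tfrac14\tau\rho^{-C_3\delta}.
\end{align*}
By \eqref{persp}, \eqref{P} and \eqref{par2},
\begin{align*}
|I_3|\le CK_{k+1}^{10}\Big(\frac{\tau_{k+1}}{h_{k+1}}+\frac{\tau_{k+1}^2}{E}\Big)\frac{\omega_k}{d_{k+1}^2}\le\tau\rho^{O(\delta)},\qquad
|I_4|\le\frac{C\mu^2\omega_k}{E\,r_{k-J}^2}\sum_i\mm_i''\le\frac\tau\rho\sum_i\mm_i''.
\end{align*}

\smallskip
\textbf{Estimate of $I_5$.} In the variables of \eqref{P} we have $s=g'$ and $|z'-g'Dv^-|\le h/\sqrt6$. Thus $(z',s)$ lies in the set where $P_{k,i}=s\Phi_i(\xi)$, with $\xi=K^2z'/s$. By \eqref{range}, $H_k\le6\tau(g'-L)$. By Lemma \ref{states}, $E\le Y_k\le4E/3$. Therefore
\begin{align*}
\theta_{k,i}\ge\frac34\Big(\frac{g'}L\Phi_i(\xi)+6\Big(1-\frac{g'}L\Big)\Big),
\end{align*}
and so
\begin{align}\label{active}
\theta_{k,i}\le\tfrac32\quad\Longrightarrow\quad g'\ge\tfrac23L\ \text{ and }\ \Phi_i(\xi)\le5.
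\end{align}
Let $\nu=(Dv^-,1)$. In block $k$, $D^2U$ is the sum of $g''\nu\otimes\nu+g'D^2v^-$ and the Hessian of the cutoffs in $x'$.

Suppose first that $|x'|_\infty\le d/2$. These cutoffs then vanish, $(z',s)=g'\nu$ and $\xi=Dw^-$. By homogeneity, $D^2P_{k,i}\,\nu=0$ and $DP_{k,i}\cdot\nu=\Phi_i(\xi)$. Hence \eqref{persp} gives
\begin{align*}
I_5=\frac{\tau K^2}{2\rho}\sum_i\Big(\mm_i'D^2\Phi_i+\frac{\tau g'}{Y_k}\mm_i''D\Phi_i\otimes D\Phi_i\Big):D^2w^-+\frac{\tau^2g''}{2Y_k}\sum_i\mm_i''(\Phi_i-6)^2.
\end{align*}
If both $\Phi_i(\xi)>5$, then stage $k$ is closed, $I_4=0$, and $I_5\ge0$ by Lemma \ref{saddle}(ii). Otherwise \eqref{active} allows us to use Lemma \ref{saddle}(iii). With \eqref{g} we get
\begin{align*}
I_4+I_5\ge\frac\tau{2\rho}\sum_i(K\mm_i'-C\mm_i'')\ge-\tau.
\end{align*}
The last step follows from \eqref{LK} and Young's inequality, which give $C\mm''\le K\mm'+C_jK^{1-j}$; we take $j>1+2/\beta$.

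Suppose now that $|x'|_\infty>d/2$. Then $\xi$ is as in Lemma \ref{saddle}(iv), and $|\xi-Dw^-|\le K^2h/g'$. This is at most $1$ if $g'\ge2L/3$. By that lemma and \eqref{active}, stage $k$ is closed. So $I_4=0$ and
\begin{align*}
\frac2\tau I_5&\ge\frac{K^2}\rho D^2\Phi(\xi):D^2w^-+\frac{g''}{g'}D^2\Phi(\xi)[Dw^--\xi]-\frac{CK^4\omega_k}{g'd^2}\\
&\ge-CK^4\Big(\frac1d+\frac h{L\rho}\Big)\ge-\rho^{O(\delta)}.
\end{align*}

\smallskip
\textbf{Conclusion.} In all cases $D^2F(DU):D^2U\ge\frac14\tau\rho^{-C_3\delta}-\tau\rho^{O(\delta)}$. This is positive once $C_3$ exceeds the implied constant and $\rho_0$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Counter}]
\textbf{The boundary datum.} Let $f_k^\pm=U_k^\pm(\cdot,1)=U_k^\pm(\cdot,-1)$. We claim that $f_j^-\le f_k^+$ wherever both are defined. By \eqref{Ua} and \eqref{Uc}, $|(\ell_{i+1}-\ell_i)\cdot x|\le\omega_i/8$ on $\overline{Q_{i+1}}$. So for $j>k$ and $x\in\overline{Q_j}$,
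\begin{align*}
f_j^-(x)\le\ell_{k+1}\cdot x+\frac18\sum_{i>k}\omega_i\le\ell_{k+1}\cdot x+\frac{\omega_{k+1}}3\le f_k^+(x).
\end{align*}
The case $j<k$ is symmetric. Hence $f(x)=\sup\{f_k^-(x):x\in\overline{Q_k}\}$ satisfies $f_k^-\le f\le f_k^+$ on $\overline{Q_k}$ for every $k$.

By \eqref{Ub} and \eqref{Uc}, $f_{k+1}^-<f_k^-$ on $\partial Q_{k+1}$. So the maximum over the indices up to $k$ is $3L_k$-Lipschitz, and it equals $f$ outside $Q_{k+1}$. Also
\begin{align*}
|Q_k|\le C\rho_{k-1}\cdots\rho_{k-N}\le C\rho_k^{(1-\delta)/(\epsilon\delta)},\qquad L_k^q\le\rho_k^{-8/\epsilon}.
\end{align*}
Thus $\sum_kL_k^q|Q_k|<\infty$ and $f\in W^{1,q}(Q_0)$.

\smallskip
\textbf{The minimizer.} Let $\Omega_k=Q_k\times(-1,1)$, and let $u$ minimize $\int_{\Omega_0}F(Dw)$ in $f+W_0^{1,p}(\Omega_0)$. We show by induction that
\begin{align}\label{trap}
U_k^-\le u\le U_k^+\qquad\text{a.e.\ in }\Omega_k.
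\end{align}
These inequalities hold on $\partial\Omega_k$ in the sense of traces. For $k=0$, and on the faces $t=\pm1$, this follows from $U_k^-\le f_k^-\le f\le f_k^+\le U_k^+$. On the lateral faces for $k\ge1$ it follows from \eqref{Ub}, because the previous step and \eqref{Uc} give $|u-\ell_k\cdot x|\le\omega_k$ in $\Omega_k$. By Lemma \ref{barrier} and convexity,
\begin{align*}
\int_{\Omega_k\cap\{u>U_k^+\}}\big(F(Du)-F(DU_k^+)\big)\ge\int_{\Omega_k}DF(DU_k^+)\cdot D(u-U_k^+)_+\ge0.
\end{align*}
Minimality and strict convexity force $(u-U_k^+)_+=0$. The lower bound is proved in the same way.

By \eqref{trap}, $u$ is bounded and $|u-\ell_{k+1}\cdot x|\le\omega_{k+1}$ in $\Omega_{k+1}$. In this box the difference quotients of $u$ with step $c_*r_k\ee_k$ are at least $L_k-1-C\omega_{k+1}/r_k\ge L_k/2$. The boxes $Q_k$ shrink to the origin and $L_k\to\infty$. So $u$ is not Lipschitz near any point $(0,t)$.

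\smallskip
\textbf{The dimension.} Given $n$, take $\epsilon=C_0\sqrt{\log n/n}$. By \eqref{JN}, if $C_0$ and $n_0$ are large absolute constants, then $\epsilon<1$ and $7N+1\le n$. We add the missing variables $z''$ by using the integrand $\jb{(z,\zeta,z'')}^p+G_0(z,\zeta)$. It satisfies \eqref{smoothpq}, also for every larger $q$, and it is smallest at $z''=0$. By Fubini's theorem, $u$ remains a local minimizer when extended as a constant in the new variables. Finally we replace $u$ by $r^{-1}u(r\,\cdot)$ with $r$ small.
\end{proof}

\section{The saddle lemma}\label{sec6}

We first construct a planar saddle which is quadratic at the origin and grows almost linearly at infinity.

\begin{lem}\label{planar}
For every $\alpha_0\in(0,1)$ there are $\alpha\in(0,\alpha_0)$, a smooth convex $\Psi\ge0$ on $\R^2$ with bounded Hessian which vanishes near $0$, and a smooth solution $V$ on $\R^2$ of
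\begin{align*}
\dv\big(2DV+D\Psi(DV)\big)=0
\end{align*}
with the following properties. Near $0$, $V$ is harmonic and $V=x_1x_2+O(|x|^6)$. Everywhere,
\begin{align*}
C^{-1}\min\{|x|,1\}\le|DV|\le C\jb x^\alpha,\qquad|D^2V|\le C\jb x^{\alpha-1}.
\end{align*}
\end{lem}

\begin{proof}
\textbf{A homogeneous solution.} Let $k>0$ be smooth, even and $2$-periodic, with $\int_0^2k=1$. Consider the first Dirichlet eigenvalues of $-y''=\lambda ky$ on $(0,4)$ and on $(0,2)$. As $k$ concentrates at the even integers, the first stays bounded. The second tends to infinity, since $y(\theta)^2\le\operatorname{dist}(\theta,\{0,2\})\int_0^2(y')^2$. After multiplying $k$ by a constant, the eigenvalues are $1$ and $\nu^2$, with $\alpha:=1/(\nu-1)<\alpha_0$.

Let $c_2$ and $\phi$ be the corresponding positive eigenfunctions, extended to $\R$ as solutions. Put $c_1(\theta)=c_2(2-\theta)$. The curve $c=(c_1,c_2)$ satisfies $c''=-kc$, and $\det(c,c')$ is a positive constant. It has the symmetries of the square and crosses the first quadrant for $0\le\theta\le2$. So it winds once around the origin in its period $8$. Define
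\begin{align*}
\Phi^0(Rc(\theta))=R^2,\qquad f(Rc(\theta))=R^\nu\phi(\theta).
\end{align*}
As bilinear forms in the basis $(c,c')$,
\begin{align*}
D^2\Phi^0=2\begin{pmatrix}1&0\\0&k\end{pmatrix},\qquad D^2f=(\nu-1)R^{\nu-2}\begin{pmatrix}\nu\phi&\phi'\\ \phi'&-\nu k\phi\end{pmatrix}.
\end{align*}
Hence $\Phi^0$ is uniformly convex with bounded Hessian, $\det D^2f<0$, and $D^2\Phi^0:(D^2f)^{-1}=0$ away from $0$. We multiply $\Phi^0$ by a constant so that $D^2\Phi^0\ge4I$.

The map $Df$ is a homogeneous local diffeomorphism of $\R^2\setminus\{0\}$ which exchanges the two positive half-axes. In the open first quadrant $Df(\xi)\cdot\xi=\nu f>0$, so the argument of $Df$ decreases there by exactly $\pi/2$. Thus $Df$ maps the first quadrant bijectively onto itself. By symmetry it is a diffeomorphism of $\R^2\setminus\{0\}$.

Let $V_0$ be the Legendre transform of $f$, so that $DV_0=(Df)^{-1}$. It is homogeneous of degree $1+\alpha$, odd in each variable and invariant under their exchange. It solves $\dv D\Phi^0(DV_0)=0$ weakly in $\R^2$, and $D_1V_0>0$ for $x_2>0$. On $\{x_2=0\}\setminus\{0\}$ we have $D_{11}V_0=0$ and $\det D^2V_0\ne0$, so $D_{12}V_0>0$ there.

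\smallskip
\textbf{Smoothing the origin.} Let $\Psi=\mm(\Phi^0-|\xi|^2)-1$. Then $|\xi|^2+\Psi=\Phi^0-1$ outside a compact set. Solve the equation of the lemma in $B_j$ with boundary values $V_0$. By uniqueness, the solutions $V_j$ have the symmetries of $V_0$. The field $2DV_0+D\Psi(DV_0)-D\Phi^0(DV_0)$ is bounded with compact support, so testing with $V_j-V_0$ gives $\int|D(V_j-V_0)|^2\le C$. By interior estimates, a subsequence converges to a smooth entire solution $V$ with the same symmetries and the same bound.

As $r\to\infty$, the functions $r^{-1-\alpha}V(r\,\cdot)$ converge to $V_0$ in $W^{1,2}_{\rm loc}$. They solve equations with the same ellipticity constants, so they converge in $C^1_{\rm loc}$. On a fixed annulus they eventually solve the equation of $\Phi^0$, so they converge in $C^2$ there by Schauder estimates. This gives the upper bounds, and the lower bound for large $|x|$. It also shows that $D_1V>0$ on large upper half-circles.

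The function $D_1V$ solves a linear elliptic equation and vanishes on $\{x_2=0\}$. By the maximum principle and Hopf's lemma, $D_1V>0$ for $x_2>0$ and $\kappa:=D_{12}V(0)>0$. By symmetry, $0$ is the only critical point of $V$. Near it $V$ is harmonic, and the symmetries allow only harmonics of degrees $2,6,10,\dots$. Replacing $V$ by $\kappa V(\cdot/\kappa)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{saddle}]
Apply Lemma \ref{planar} with $\alpha_0=\beta/12$, so that $T^\alpha\le K^{1/12}$. Write $x=(x_1,x_2)$ and $\xi=(\xi_1,\xi_2)$ in $\R^3\times\R^3$. Put $R=K^{4/3}$, $\eta=K^{-2}$ and
\begin{gather*}
v(x)=R^2\sum_{j=1}^3V\Big(\frac{x_{1j}}R,\frac{x_{2j}}R\Big),\qquad\Psi_R(\xi)=R^2\sum_{j=1}^3\Psi\Big(\frac{\xi_{1j}}R,\frac{\xi_{2j}}R\Big),\\
\Phi_1=(1-\eta)|\xi_1|^2+\eta|\xi_2|^2+\tfrac12\Psi_R,\qquad\Phi_2=\eta|\xi_1|^2+(1-\eta)|\xi_2|^2+\tfrac12\Psi_R.
\end{gather*}
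Then $\dv D\Phi(Dv)=0$, $|D^2v|\le C$ and $|Dv|\ge C^{-1}\min\{|x|,R\}$. For $|x|_\infty\le2T$ we have $|Dv|\le CK^{17/12}$.

For a small absolute constant $\varsigma\le1/(400k_*)$, define on $\R^3$
\begin{align*}
\psi(y)=\int_{|y|}^\infty\frac{t\,dt}{\jb t\jb{\varsigma t}^2}.
\end{align*}
This function is positive, bounded and superharmonic. It satisfies $D^2\psi\le\varsigma I$ everywhere and $D^2\psi\le-I/40$ for $|y|\le3$. Let $\chi_0\ge0$ be smooth, equal to $1$ on $[0,4]$ and to $0$ on $[5,\infty)$. With a large absolute constant $C_1$, set
\begin{align*}
\Gamma(x)=\frac{C_1}K\big(\psi(x_1)+\psi(x_2)\big)\chi_0\Big(\frac{|x_1|}K\Big)\chi_0\Big(\frac{|x_2|}K\Big).
\end{align*}
Then $\norm\Gamma_{C^2}\le C/K$. Since $|D\psi(y)|\le C|y|^{-2}$, we also have $\Delta\Gamma\le C_2K^{-3}$.

Let $\varepsilon=2C_2K^{-3}$ and
\begin{align*}
v^\varepsilon(x)=\max_y\Big\{v(y)-\frac{|x-y|^2}{2\varepsilon}\Big\},\qquad v_\varepsilon(x)=\min_y\Big\{v(y)+\frac{|x-y|^2}{2\varepsilon}\Big\}.
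\end{align*}
These functions are smooth, and on $[-T,T]^6$ they differ from $v$ by at most $\varepsilon|Dv|^2\le CK^{-1/6}$. Define
\begin{align*}
w^-=v^\varepsilon-\Gamma-\tfrac12K^{-1/7},\qquad w^+=v_\varepsilon+\Gamma+\tfrac12K^{-1/7}.
\end{align*}
Then $w^-\le v\le w^+$. We verify (i)--(iv) for $w^-$; the proof for $w^+$ is the same with signs reversed.

\smallskip
\textbf{Proof of (i), (ii) and (iv).} The maximum point is $y=x+\varepsilon Dv(y)$, so $|x-y|\le K^{-1}$. With $H=D^2v(y)$,
\begin{align*}
Dv^\varepsilon(x)=Dv(y),\qquad D^2v^\varepsilon(x)=H(I-\varepsilon H)^{-1}\ge H+\tfrac\varepsilon2H^2.
\end{align*}
This and the bounds above give (i). Since $D^2\Phi\ge2I$, we also get
\begin{align}\label{strict}
D^2\Phi(Dv^\varepsilon):D^2v^\varepsilon\ge\varepsilon\operatorname{tr}(H^2),
\end{align}
which is (ii) outside the support of $\Gamma$. On any region $|x|\le CK$, the expansion of $V$ shows that
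\begin{align}\label{inner}
Dw^-=(x_2,x_1)+O(K^{-1/3}),\qquad D^2v^\varepsilon=\begin{pmatrix}0&I\\I&0\end{pmatrix}+O(K^{-4/3}),
\end{align}
and $\Psi_R$ vanishes near the values of $Dw^-$ and $Dv^\varepsilon$. There \eqref{strict} gives $2\Delta w^-\ge\varepsilon-2\Delta\Gamma\ge0$. This proves (ii).

In (iv), $x$ lies outside the support of $\Gamma$. Both $\Phi$ and $v^\varepsilon$ are sums of three planar functions, and \eqref{strict} holds in each plane. A plane in which $\xi$ agrees with $Dw^-$ therefore gives a nonnegative contribution. In any other plane, the Hessian of $v^\varepsilon$ is at most $C(T/R)^{\alpha-1}\le CK^2/T$. Finally $|Dw^-(x)|\ge R/C$ and $\Phi_i(\xi)\ge K^{-2}|\xi|^2$, which gives the last claim of (iv).

\smallskip
\textbf{Proof of (iii).} By symmetry assume $\Phi_1(\xi)\le5$. Then $|\xi_1|\le5/2$ and $|\xi_2|\le5K/2$. The lower bound on $|Dv|$ gives $|x|\le CK$, and then \eqref{inner} gives $|x_2|\le3$ and $|x_1|\le3K$. Hence
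\begin{align*}
S:=D^2w^-(x)=\begin{pmatrix}0&I\\I&0\end{pmatrix}-\frac{C_1}K\begin{pmatrix}D^2\psi(x_1)&0\\0&D^2\psi(x_2)\end{pmatrix}+O(K^{-4/3}).
\end{align*}
The first matrix is orthogonal to $D^2\Phi_i$. Its contribution to $S[D\Phi_i]$ is $8\eta(1-\eta)\xi_1\cdot\xi_2$.

If also $\Phi_2(\xi)\le5$, then $|\xi_2|\le5/2$ and $|x_1|\le3$. The rest of $S$ is then at least $C_1I/(50K)$. So $D^2\Phi_i:S\ge1/K$ and $S[D\Phi_i]\ge-CK^{-2}$ for $i=1,2$, which proves (iii) in this case.

If $\Phi_2(\xi)>5$, then $a_2=1$ and $c_2=0$. The properties of $\psi$ and the bound $|D\Phi_1|^2\le4\Phi_1\le20$ give
\begin{align*}
D^2\Phi_2:S\ge\frac{C_1}{10K},\qquad D^2\Phi_1:S\ge-\frac1K,\qquad S[D\Phi_1]\ge-\frac{51+20\varsigma C_1}K.
\end{align*}
The left-hand side in (iii) is thus at least $K^{-1}(C_1/20-1-51k_*)$. This is at least $2/K$ when $C_1$ is large, and the proof is complete.
\end{proof}

\end{document}
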